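\documentclass[11pt]{amsart}
\usepackage{amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\El}{\mathcal{E}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hypersurfaces moving by high powers of curvature]
{Hypersurfaces moving by high powers of the $k$th mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every closed strictly convex hypersurface in $\R^{n+1}$ shrinks to
a round point under the flow by $E_k^\beta$, where $E_k$ is any of the mean
curvatures and $\beta$ exceeds a constant depending only on $n$. No pinching or
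symmetry is assumed. We also extend the theorem of Andrews and Chen on surfaces
moving by $K^{\alpha/2}$, $1\le\alpha\le2$, to a general class of speeds of the
same degrees.
\end{abstract}

\maketitle

\section{INTRODUCTION}

Let $n\ge2$. We consider closed, smooth, strictly convex hypersurfaces
$M_t=X(\Sph^n,t)$ of $\R^{n+1}$ which contract according to
\begin{equation}\label{flow}
\frac{\partial X}{\partial t}=-F\nu .
\end{equation}
Here $\nu$ is the outer unit normal, and strictly convex means that the principal
curvatures $\kappa_i$ are positive. The speed $F$ is a smooth symmetric function
of the $\kappa_i$ with $\partial F/\partial\kappa_i>0$, homogeneous of degree
$\alpha$, with $F(1,\dots,1)=1$. The main examples are the powers of
$E_k=\binom nk^{-1}\sigma_k(\kappa)$. Thus $nE_1=H$ is the mean curvature and
$E_n=K$ is the Gauss curvature.

The flows by powers of $K$ go back to Firey \cite{Firey}. For surfaces, Andrews
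\cite{Stones} proved that the limiting shape is a sphere when $F=K$, and Andrews
and Chen \cite{AC} did so for $F=K^{\alpha/2}$, $1\le\alpha\le2$. By work of Guan
and Ni \cite{GN}, Andrews, Guan and Ni \cite{AGN}, and Brendle, Choi and
Daskalopoulos \cite{BCD}, this is now known for $K^\beta$ in all dimensions when
$\beta>1/(n+2)$.

For $E_k^\beta$ with $k<n$, arbitrary convex initial data have been treated for
few exponents. The case $\beta=1/k$ is due to Huisken \cite{Huisken} for $k=1$
and to Andrews \cite{Pinching} in general. Luo, Wei, Zhang and Zhou \cite{LWZZ}
recently settled $\beta=1$ by finding a monotone entropy. For surfaces moving by
$H^\beta$, Schn\"urer and Schulze \cite{Schn,Schu} covered $1\le\beta\le5$, and
an extension to about $5.16$ is announced in \cite{AC}. Other results require
the initial curvatures to be pinched \cite{Schu,AS,AM}, or require axial symmetry
and an upper bound on $\beta$ \cite{LWW}.

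Our main result covers all large exponents, for every $n$ and $k$.

\begin{theorem}\label{main}
For each $n\ge2$ there is $\beta_0(n)$ with the following property. Let
$1\le k\le n$, $\beta\ge\beta_0(n)$, $F=E_k^\beta$ and $\alpha=k\beta$. For every
closed, smooth, strictly convex $M_0\subset\R^{n+1}$, the solution of
\eqref{flow} stays smooth and strictly convex until it shrinks to a point $q$ at
a finite time $T$, and
\[
\tilde X(t)=\frac{X(t)-q}{((1+\alpha)(T-t))^{1/(1+\alpha)}}
\]
converges in $C^\infty$ as $t\to T$ to an embedding whose image is the unit sphere.
\end{theorem}

For $k=n$ this is contained in \cite{AGN,BCD}. For every $k<n$ it appears to be
new, even for surfaces moving by $H^\beta$. For $k=2$ it confirms, for large
exponents, the conjecture of Alessandroni and Sinestrari \cite{AS} that their
pinching hypothesis is unnecessary. We do not compute $\beta_0(n)$, and the full
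range $\beta\ge1/k$ is not settled here.

In the range of degrees considered in \cite{AC} we can enlarge the class of speeds.

\begin{theorem}\label{surfaces}
Let $n=2$ and $1\le\alpha\le2$, and put
$p(\lambda)=\lambda\frac{d}{d\lambda}\log F(\lambda,1)$. If
$0\le dp/d\lambda\le2$ for $0<\lambda\le1$, then the conclusion of
Theorem~\ref{main} holds for the speed $F$.
\end{theorem}

The theorem of \cite{AC} is the case of constant $p$. Up to a constant factor,
Theorem~\ref{surfaces} includes all speeds $H^a|A|^bK^c$ with $a,b,c\ge0$ and
$1\le a+b+2c\le2$, where $|A|^2=\kappa_1^2+\kappa_2^2$. Its proof uses the
pinching quantity proposed in \cite{AC}.

In both theorems, existence and contraction to a point are known \cite{AMZ}, and
what has to be found is the limiting shape. For Theorem~\ref{main} we show that
an isoperimetric ratio is eventually monotone. The ratio can increase on a long
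cylinder, but only if its length is exponentially large in $\beta$. On the other
hand, a curvature estimate shows that the sides of a cylinder longer than a fixed
power of $\beta$ would, at suitable late times, move too slowly to disappear by
time $T$.

Several ingredients have precedents. The same isoperimetric ratio, and the use
of Schneider's theorem on curvature measures, appear in the work of Andrews and
Wei \cite{AW} on volume preserving flows. The product of the speed and the largest
principal radius is central in \cite{BCD}. We replace the speed by the distance
travelled in a short time, which leads to an estimate of Pogorelov's type (compare
\cite{CW}). Near the sphere we use Reilly's proof of Minkowski's inequality
\cite{Reilly} quantitatively, in the spirit of \cite{KM,SvH}.

\section{PROOF OF THE THEOREMS}

The case $\alpha=1$ of Theorem~\ref{surfaces} is contained in \cite{Nonconcave},
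so we assume $\alpha>1$. Put $N=n+1$. Let $\Omega_t$ be the body bounded by $M_t$
and $u(z,t)$, $z\in\Sph^n$, its support function. The point with normal $z$ is
$X=uz+\nabla u$. The principal radii $r_1\ge\dots\ge r_n$ are the eigenvalues of
$\rr_{ij}=\nabla_i\nabla_ju+u\delta_{ij}$, and we compute in an orthonormal
eigenbasis $e_i$. The tensor $\nabla\rr$ is totally symmetric, and
\begin{equation}\label{commute}
\nabla_1\nabla_1\rr_{ii}=\nabla_i\nabla_i\rr_{11}+r_i-r_1 .
\end{equation}

Write $F=f(\rr)^{-\alpha}$. In both theorems $f$ is concave and vanishes on the
boundary of the positive cone. This is classical for
$f=(E_n/E_{n-k})^{1/k}$, and is checked in Section~\ref{pinching} for
Theorem~\ref{surfaces}. For such speeds there is a unique smooth strictly convex
solution, which shrinks to a point $q$ at a finite time $T$
\cite[Section 6]{AMZ}. By the Harnack inequality \cite[Theorem 5.6]{Harnack},
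\begin{equation}\label{harnack}
t^{\alpha/(1+\alpha)}F(z,t)\quad\text{is nondecreasing in $t$ for each $z$.}
\end{equation}

We change the time variable, without rescaling lengths. Set
\[
\rho=((1+\alpha)(T-t))^{1/(1+\alpha)},\qquad \tau=-\log\rho,\qquad
S=\rho^{1+\alpha}F,
\]
so that $\partial_\tau u=-S$, and index the bodies by $\tau$ when convenient. By
comparison with spheres, $\rho$ lies between the inradius and the circumradius.
Fix $\tau_0$ so that $t\ge T/2$ for $\tau\ge\tau_0-1$. Since
$u-q\cdot z=\int_t^TF$, \eqref{harnack} gives
\begin{equation}\label{speed}
S\le4\alpha(u-q\cdot z)\qquad(\tau\ge\tau_0).
\end{equation}

Let $a^{ij}=-\partial S/\partial\rr_{ij}$, with eigenvalues $a^i>0$, and let
$\PP=\partial_\tau-a^{ij}\nabla_i\nabla_j$. We have $\sum a^ir_i=\alpha S$ and
$\nabla_iX=r_ie_i$, and
\begin{gather}
\PP u=u\tr a-(1+\alpha)S,\qquad \PP z=z\tr a,\qquad \PP X=(\alpha-1)Sz,
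\label{evol}\\
\PP\rr_{11}=(\alpha-1)S-r_1\tr a-\ddot S(\nabla_1\rr,\nabla_1\rr).\label{evolr}
\end{gather}
Here $\ddot S\ge0$ is the second derivative of $S$ with respect to $\rr$.
Whenever we apply the maximum principle to a quantity increasing in $r_1$, we
replace $r_1$ by its smooth lower support $\rr_{11}$, extending $e_1$ by parallel
transport along geodesics from the point in question.

In Sections~\ref{radius}--\ref{ratio} we take $F=E_k^\beta$. Unless otherwise
stated, the positive constants $c,C$ depend only on $n$, and $\beta$ is large in
terms of $n$.

\subsection{Estimates for the largest radius}\label{radius}
Put $\sigma=1/(1+\alpha)$, and for $\tau\ge\tau_0$ define
\[
\Phi(z,\tau)=u(z,\tau-\sigma)-u(z,\tau)>0,\qquad Z=\Phi r_1,\qquad
\ell=\log\rr_{11}.
\]
In this subsection a subscript on $u,\Phi,\ell$, or on the auxiliary functions
introduced below, denotes a derivative on $\Sph^n$.

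\begin{lemma}\label{basic}
We have $\Phi\le6S/\alpha$, and
\begin{align}
\PP\Phi&\le\Phi\tr a-S,\label{evolPhi}\\
\PP\ell&\le-\tr a+\frac{\alpha S}{r_1}+2a^1\ell_1^2-\sum_ia^i\ell_i^2 .
\label{evoll}
\end{align}
At a spatial maximum of $Z$ where $Z\ge4\alpha(\diam\Omega_{\tau-\sigma})^2$, we
have $\partial_\tau\log Z\le-\alpha/12$.
\end{lemma}

\begin{proof}
By \eqref{harnack}, $S(z,\tau')\le2eS(z,\tau)$ for
$\tau-\sigma\le\tau'\le\tau$. This gives the first claim. Let a prime denote
evaluation at time $\tau-\sigma$, and put $y=S'/S=e(f/f')^\alpha$. Since $f$ is
concave and homogeneous of degree one,
\[
a^{ij}\rr'_{ij}\ge\alpha Sf'/f=\alpha S(e/y)^{1/\alpha}\ge S(\alpha+1-\log y).
\]
Hence
$\PP\Phi-\Phi\tr a=(1+\alpha)S-S'-a^{ij}\rr'_{ij}\le-S(y-\log y)\le-S$.

The numbers $a^ir_i$ are proportional to $\kappa_i\,\partial E_k/\partial\kappa_i$,
so $a^ir_i\ge a^1r_1$. Equivalently, $(a^i-a^1)/(r_1-r_i)\ge a^i/r_1$ when
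$r_i<r_1$. In the formula for second derivatives of a function of eigenvalues
\cite[Theorem 5.1]{Pinching}, the remaining terms are nonnegative by convexity of
$S$. Thus
\[
\ddot S(\nabla_1\rr,\nabla_1\rr)\ge2\sum_{i>1}\frac{a^i}{r_1}(\nabla_1\rr_{1i})^2
=2r_1\sum_{i>1}a^i\ell_i^2 ,
\]
and by continuity this also holds at repeated eigenvalues. Now \eqref{evoll}
follows from \eqref{evolr}.

At a maximum of $Z$ we have $\ell_i=-\Phi_i/\Phi$. Using $a^1\le\alpha S/r_1$,
we get
\[
\partial_\tau\log Z\le\frac S\Phi
\Big(-1+\frac{2\alpha(\Phi^2+|\nabla\Phi|^2)}Z\Big).
\]
The last claim follows, since $\Phi^2+|\nabla\Phi|^2=|X'-X|^2$ and
$S/\Phi\ge\alpha/6$.
\end{proof}

This will bound $Z$ in terms of the squared diameter. In the middle of a long thin
body, one factor of the diameter can be replaced by the thickness.

\begin{lemma}\label{local}
Let $A\ge1$, and allow the constants and the lower bound on $\beta$ to depend on
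$A$. Let $U\subset\R^N$ be a subspace with $1\le\dim U\le n-k$, and let
$\pi,\pi^\perp$ be the projections onto $U,U^\perp$. Suppose that $0<L\le D$,
\begin{equation}\label{scales}
\alpha^{-A}D\le B\le\alpha^{-11}L^2/D,
\end{equation}
and that the following hold for $\tau\in[s_-,s_+]\subset[\tau_0,\infty)$:
\begin{enumerate}
\item[(a)] $\Omega_\tau$ has the origin in its interior and contains
$\{X\in U:|X|\le L\}$;
\item[(b)] $|\pi^\perp X|\le B$ on $\Omega_\tau$, and $\diam\Omega_\tau\le D$;
\item[(c)] $S\le A\alpha u$ and $Z\le\alpha^2D^2$.
\end{enumerate}
Put $\delta=\alpha^{-2}$, $R=L/14$ and $R_0=\alpha^{-2}R$. Then
\[
Z\,(\Phi/u)^\delta\le C\alpha^3BD\qquad\text{where }|\pi X|\le R_0
\text{ and }s_-+2\le\tau\le s_+ .
\]
\end{lemma}

\begin{proof}
We work in the region $|\pi X|\le R$, $s_-+1\le\tau\le s_+$. By (a),
$L|\pi z|\le u$, so $u=X\cdot z\le u/14+B$. With Lemma~\ref{basic} this gives
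\begin{equation}\label{sizes}
\Phi\le Cu\le CB,\qquad |\nabla u|\le D,\qquad|\nabla\Phi|\le D .
\end{equation}
Define
\begin{gather*}
\varphi=\log\frac\Phi u,\qquad \zeta=\frac{L\,\pi z}{3u},\qquad
\chi=\frac{|\pi^\perp X|^2}{\alpha^2B^2}-\frac{|\pi X|^2}{R_0^2},\\
\gamma=\delta(|\zeta|^2+\chi),\qquad G=\log r_1+\log u+(1+\delta)\varphi+\gamma .
\end{gather*}
Then $|\zeta|\le1/3$, $\gamma\le1$, and $e^G=Z(\Phi/u)^\delta e^\gamma\le CZ$.
Since $R\ge\alpha^6B$, the Euclidean gradient of $\chi$ has length at most
$4/(\alpha^2B)$. In particular $|\chi_i|\le4r_i/(\alpha^2B)$. We claim that
\begin{equation}\label{claim}
\PP G\le-\alpha/12\quad\text{at an interior spatial maximum of $G$ with }
Z\ge\alpha^3BD .
\end{equation}

Put $\Lambda=\sum a^ir_i^2$. The numbers $a^ir_i^2$ are proportional to
$\partial E_k/\partial\kappa_i$. For $i\le n-k+1$ this derivative contains the
product of the $k-1$ largest curvatures, so $a^ir_i^2\ge c\Lambda$. The span of
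$e_1,\dots,e_{n-k+1}$ contains a unit vector of $U^\perp$, because $\dim U\le n-k$.
Hence $\sum a^ir_i^2|\pi^\perp e_i|^2\ge c\Lambda$. As $R_0\ge\alpha^4B$,
\eqref{evol} gives
\[
\PP\chi\le\frac{CS}{u}-\frac{c\Lambda}{\alpha^2B^2}.
\]
With $\omega_i=u_i/u$, \eqref{evol} and \eqref{evolPhi} also give
\begin{align*}
\PP\log u&=\tr a-(1+\alpha)\frac Su+\sum a^i\omega_i^2,\\
\PP\varphi&\le-\frac S\Phi+(1+\alpha)\frac Su
+\sum a^i(\varphi_i^2+2\omega_i\varphi_i),\\
\PP|\zeta|^2&=2(1+\alpha)\frac Su|\zeta|^2
+2\sum a^i\big(\omega_i(|\zeta|^2)_i-|\zeta_i|^2\big).
\end{align*}
At the maximum, $\ell_i=-\omega_i-\xi_i$ with $\xi_i=(1+\delta)\varphi_i+\gamma_i$.
Combining these formulas with \eqref{evoll}, we obtain
\begin{align*}
\PP G\le{}&-\frac S\Phi+\frac{CS}{\alpha u}+\frac{\alpha S}{r_1}
-\frac{c\Lambda}{\alpha^4B^2}+2a^1\ell_1^2\\
&+\sum a^i\big((1+\delta)\varphi_i^2-\xi_i^2-2\delta|\zeta_i|^2
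-2\delta\omega_i\chi_i\big).
\end{align*}

We estimate the gradient terms. By Cauchy's inequality,
\[
(1+\delta)\varphi_i^2=\frac{(\xi_i-\gamma_i)^2}{1+\delta}
\le\xi_i^2+\frac{\gamma_i^2}\delta,\qquad
\gamma_i^2\le\delta^2(|\zeta_i|^2+2\chi_i^2).
\]
By \eqref{sizes}, $2\ell_1^2\le CD^2/\Phi^2+4\gamma_1^2$, and
$a^1/\Phi^2\le\Lambda/Z^2$. So for $\delta\le1/8$ the gradient terms, including
$2a^1\ell_1^2$, total at most
\begin{equation}\label{gradterms}
\frac{CD^2\Lambda}{Z^2}
+\delta\sum a^i\big(-\tfrac12|\zeta_i|^2+3\chi_i^2+2|\omega_i\chi_i|\big).
\end{equation}
Now $|u_i|=|X\cdot e_i|\le R|\pi e_i|+B$. If $|u_i|>2B$, then
$|\pi e_i|\ge|u_i|/(2R)$, and
$\zeta_i=\frac L{3u}\pi e_i-\omega_i\zeta$ has length at least $2|\omega_i|$.
Thus in all cases $|\omega_i|\le\frac12|\zeta_i|+2B/u$, and
\[
2|\omega_i\chi_i|\le\tfrac12|\zeta_i|^2+\tfrac12\chi_i^2+\frac{16r_i}{\alpha^2u}.
\]
The second term of \eqref{gradterms} is therefore at most
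$C\Lambda/(\alpha^6B^2)+CS/(\alpha u)$. Using \eqref{sizes} again, for large
$\alpha$ we arrive at
\[
\PP G\le-\frac S\Phi\Big(1-\frac C\alpha-\frac{C\alpha B^2}Z\Big)
-\Lambda\Big(\frac c{\alpha^4B^2}-\frac{CD^2}{Z^2}\Big),
\]
which proves \eqref{claim}.

By (c), $e^G\le C\alpha^2D^2$ throughout the region. Where $|\pi X|=R$ we have
$\gamma\le1-\alpha^2$, so there $e^G\le C\alpha^2e^{-\alpha^2}D^2\le BD$ by
\eqref{scales}. The maximum principle now gives
\[
e^G\le C\max\big\{\alpha^3BD,\ \alpha^2D^2e^{-\alpha(\tau-s_--1)/13}\big\}.
\]
For $\tau\ge s_-+2$ the first entry is the larger. Finally, $\gamma\ge-1$ where
$|\pi X|\le R_0$.
\end{proof}

\subsection{Exclusion of long cylinders}\label{cylinders}
For a convex body $\Omega\subset\R^N$, let $w_i$ be the largest radius of an
$(N+1-i)$-dimensional ball in $\Omega$. Then
$w_1\le\dots\le w_N=\frac12\diam\Omega$, and each $w_i$ is monotone under
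inclusion. The John ellipsoid $x+\El$ of $\Omega$ satisfies
$x+\El\subset\Omega\subset x+N\El$, so its $i$th semi-axis lies between $w_i/N$
and $w_i$. For this and other standard facts on convex bodies see \cite{Book}.

We first relate the dimensions of $\Omega_\tau$ to its remaining lifetime.

\begin{lemma}\label{life}
Let $\tau\ge\tau_0$ and $x+\El\subset\Omega_\tau$, where $\El$ is a centred
ellipsoid with support function $h$ and semi-axes $b_1\le\dots\le b_N$. Put
$\Theta(\El)=b_1\cdots b_k\,b_{k+1}^{1/\beta}$.
\begin{enumerate}
\item[(i)] We have $\Theta(\El)\le C\rho^{k+1/\beta}$.
\item[(ii)] Let $Y$ be the span of the first $k+1$ axes, and
$\Sigma=\partial\Omega_\tau\cap(x+Y)$. If $\Sigma\subset x+A\El$ and
$S\le A\alpha h(\nu)$ on $\Sigma$, then $\Theta(\El)\ge c(n,A)\rho^{k+1/\beta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $x=0$ and coordinates along the axes, and put $\Pi=b_1\cdots b_k$.

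(i) Write $z^{(i)}=(z_i,\dots,z_N)$, $y=|z^{(k+1)}|$ and
$Q=(|z_k|^{3/2}+y^{3/2})^{2/3}$. We use the convex barrier
\[
v(z,t)=\frac1{k+3}\Big(\sum_{i<k}b_i|z^{(i)}|+b_kQ+\lambda(t)y\Big),
\]
where $\lambda$ decreases linearly in $t$ from the initial value $b_{k+1}$.
Initially $v<h\le u$. Suppose that $u$ first touches $v$ at $z\in\Sph^n$ while
$\lambda>0$, and extend $u$ homogeneously to $\R^N$. Each summand of $v$ is convex,
so its second difference quotients at $z$ are bounded. This forces $y\ne0$, and
then $z_k\ne0$. Thus $v$ is smooth at $z$, and $D^2u$ dominates the Hessian of
each summand.

The Hessian of $|z^{(i)}|$ has $N-i$ eigenvalues at least $1$. That of $Q$ has the
eigenvalue $(yQ)^{-1/2}$ with multiplicity $n-k$, and the further eigenvalue
$\frac12Q^{-2}(z_k^2+y^2)(|z_k|y)^{-1/2}$. These $N-k$ eigenvalues are at least
$cy^{-1/2}$. So the $i$th smallest principal radius is at least $cb_i$ for $i<k$,
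and the $k$th smallest is at least $cb_ky^{-1/2}$. For $\beta\ge2$ it follows that
$F\le(C_0/\Pi)^\beta y$, with $C_0=C_0(n)$. The choice
$d\lambda/dt=-2(k+3)(C_0/\Pi)^\beta$ therefore makes contact impossible while
$\lambda>0$. Hence $\rho^{1+\alpha}\ge T-t\ge cb_{k+1}(\Pi/C_0)^\beta$, which is (i).

(ii) Let $X\in\Sigma$ have normal $z=z_Y+z_{Y^\perp}$. Then
\[
b_{k+1}|z_{Y^\perp}|\le h(z)\le X\cdot z\le Ab_{k+1}|z_Y|,
\]
so $|z_Y|\ge c$ and $S\le A^2\alpha b_{k+1}$. The Gauss curvature $K_\Sigma$ of
$\Sigma$ in $Y$ is $|z_Y|^{-k}$ times a principal $k\times k$ minor of the second
fundamental form of $\partial\Omega_\tau$. Since $\alpha^{1/\beta}\le C$,
\[
K_\Sigma\le CE_k=C(S\rho^{-1-\alpha})^{1/\beta}
\le Cb_{k+1}^{1/\beta}\rho^{-k-1/\beta}.
\]
The projection of $\Sigma$ along the $(k+1)$st axis has volume
$\frac12\int_{\Sph^k}|z_{k+1}|K_\Sigma^{-1}$, and this is at most $C\Pi$.
That proves (ii).
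\end{proof}

By \eqref{speed}, both parts apply to the John ellipsoid of $\Omega_\tau$. Writing
$\asymp$ for equality up to factors depending only on $n$, we obtain
\begin{equation}\label{product}
w_1\cdots w_k\,w_{k+1}^{1/\beta}\asymp\rho^{k+1/\beta}\qquad(\tau\ge\tau_0).
\end{equation}

Let $\hat D(\tau)=\rho^{-1}\diam\Omega_\tau\ge1$. After increasing $\tau_0$, there
are arbitrarily large $\tau_1$ such that
\begin{equation}\label{record}
\hat D(\tau)\le2\hat D(\tau_1)\qquad\text{for }\tau_0-1\le\tau\le\tau_1 .
\end{equation}
Indeed, if $\hat D$ is unbounded we take times at which it reaches a new maximum.
Otherwise we take times at which it is close to its upper limit.

\begin{theorem}\label{nocylinder}
There are constants $\Gamma$ and $m$, depending only on $n$, such that for every
sufficiently large $\tau_1$ satisfying \eqref{record}, the body
$\Omega=\Omega_{\tau_1-N\Gamma}$ has $w_{k+1}\ge\alpha^{-m}\diam\Omega$.
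\end{theorem}

How large $\tau_1$ must be may depend on the solution.

\begin{proof}
The constant $\Gamma\ge3$ is fixed at the end. Put $s_i=\tau_1-i\Gamma$ and
$L_i=\alpha^{-m_i}D$ for $0\le i\le N$, where
\[
D=\diam\Omega_{s_N},\qquad m_0=1,\qquad m_{i+1}=3m_i+12,\qquad m=m_N .
\]
Suppose for a contradiction that $w_{k+1}(s_N)<L_N$.

\emph{Step 1: the hypotheses of Lemma~\ref{local}.}
By Lemma~\ref{basic} and \eqref{record}, on $[\tau_0,\tau_1]$ the logarithm of
$e^{2\tau}\max Z$ decreases at rate at least $\alpha/12-2\ge1$ whenever
$e^{2\tau}\max Z\ge C\alpha\hat D(\tau_1)^2$. Thus for large $\tau_1$,
\[
Z\le C\alpha\hat D(\tau_1)^2e^{-2\tau}\le C\alpha e^{2N\Gamma}D^2\le\alpha^2D^2
\qquad\text{on }[s_N,s_0].
\]

Let $j_i$ be the number of indices $l$ with $w_l(s_i)\ge L_i$. This is
nondecreasing in $i$, and $j_N\le n-k$ by assumption. Also $j_0\ge1$, since
\eqref{record} gives $w_N(s_0)\ge\frac14e^{-N\Gamma}D\ge L_0$. So for some $i$ we
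have $j_i=j_{i+1}=j$, with $1\le j\le n-k$. Put $s_-=s_{i+1}$, $s_+=s_i$ and
$L=L_i/N$. Move the origin to the centre of the John ellipsoid of $\Omega_{s_+}$,
and let $U$ be the span of its $j$ longest axes. Then (a) holds. As
$-q/N\in\Omega_{s_+}$, \eqref{speed} gives $S\le4(N+1)\alpha u$ on $[s_-,s_+]$,
so (c) holds.

If $X\in\Omega_{s_-}$, then $\Omega_{s_-}$ contains the cone with vertex $(L/D)X$
over the disc in (a). The vertex is within distance $L$ of the origin, so this
cone contains a $(j+1)$-dimensional ball of radius $c(L/D)|\pi^\perp X|$. That
radius is less than $L_{i+1}$, because $j_{i+1}=j$. Hence (b) holds with
$B=CL_{i+1}D/L$, where $C\ge1$. Finally $B\ge\alpha^{-m}D$ and
$BD/L^2\le C\alpha^{-12}$, which gives \eqref{scales}. So Lemma~\ref{local}
applies, with $A=A(n)$.

\emph{Step 2: an inscribed ellipsoid.}
Put $s=s_-+2$. Let $2x+\El_0$ be the John ellipsoid of $\Omega_s\cap U^\perp$ in
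$U^\perp$, and let $h_0$ be the support function of $\El_0$. Let $\El$ be the
ellipsoid with support function
\[
h(z)=\tfrac12\big(h_0(z)^2+R_0^2|\pi z|^2\big)^{1/2}.
\]
By convexity and (a), $x+\El\subset\Omega_s$. If $X\in\Omega_s$ and
$|\pi X|\le R_0$, then $\frac12\pi^\perp X$ is the midpoint of $X$ and $-\pi X$,
so it lies in $\Omega_s\cap U^\perp$. This set contains the origin and lies in
$2x+N\El_0$, so $\pi^\perp X\in4N\El_0$. Thus
\begin{equation}\label{inside}
\Omega_s\cap\{|\pi X|\le R_0\}\subset C\El .
\end{equation}
In particular $u\le Ch$ wherever $|\pi X|\le R_0$ and $\tau\ge s$. Since
$B\le R_0$ and $\dim U^\perp\ge k+1$, the $k+1$ shortest axes of $\El$ lie in
$U^\perp$. So Lemma~\ref{life}(ii) applies, and
\begin{equation}\label{thick}
\Theta(\El)\ge c\rho(s)^{k+1/\beta}.
\end{equation}

\emph{Step 3: half of the ellipsoid survives.}
Let $\mu(\tau)=1-(\tau-s_--1)/(2\Gamma)$, which lies in $[\frac12,1]$ on
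$[s_-+1,s_+]$. We claim that $x+\mu(\tau)\El\subset\Omega_\tau$ on this interval.
This is true up to time $s$, when the inclusion is strict. Suppose that contact
first occurs at a time $\tau\in(s,s_+]$, at a point with normal $z$. There
$|\pi X|\le R_0$ and $u\le Ch$, and the inclusion at time $\tau-\sigma$ gives
\[
\Phi\ge\big(\mu(\tau-\sigma)-\mu(\tau)\big)h=\frac{\sigma h}{2\Gamma}.
\]
For a unit vector $e\in U$ we have $R_0|z\cdot e|\le R_0u/L\le C\alpha^{-2}h$.
Comparing Hessians at the contact point,
\[
r_1\ge\mu D^2h(e,e)=\frac{\mu R_0^2}{4h}
\Big(1-\frac{R_0^2(z\cdot e)^2}{4h^2}\Big)\ge\frac{R_0^2}{16h}.
\]
Therefore $Z(\Phi/u)^\delta\ge c(n,\Gamma)\alpha^{-6}L^2$. But Lemma~\ref{local}
bounds the same quantity by $C\alpha^3BD\le C\alpha^{-8}L^2$. For large $\alpha$
this is impossible, and the claim follows.

Lemma~\ref{life}(i) at time $s_+$ now gives
$\Theta(\frac12\El)\le C\rho(s_+)^{k+1/\beta}$. With \eqref{thick} this yields
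$e^{\Gamma-2}=\rho(s)/\rho(s_+)\le C$, where $C$ does not depend on $\Gamma$.
We reach a contradiction by choosing first $\Gamma$, and then $\beta$, large in
terms of $n$.
\end{proof}

\subsection{The isoperimetric ratio}\label{ratio}
In this subsection, integrals with no stated domain are over $\partial\Omega$ with
its area measure. Let $V_j$ be the $j$th intrinsic volume, normalized to be $1$ on
the unit ball. Then $V_j\asymp w_{N-j+1}\cdots w_N$, and
\[
|\Sph^n|V_j=\int E_{n-j}\quad(j\le n),\qquad
|\Sph^n|V_j=\int uE_{N-j}\quad(j\ge1).
\]
Under an outward normal variation $\psi$, the derivative of $|\Sph^n|V_j$ is
$j\int\psi E_{N-j}$. By the Alexandrov--Fenchel inequalities, $V_j/V_{j+1}$ is
nondecreasing in $j$.

Call a smooth strictly convex body \emph{normalized} if its John ellipsoid is
centred at the origin and $V_{N-k}=V_N$. This can always be arranged by a
translation and a dilation. For such a body we write $g=E_k$. Then $\int(g-1)u=0$,
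and we put
\[
\varepsilon(\Omega)=\frac{\int(g-1)_+u}{\int u}=\frac{\int|g-1|u}{2\int u}.
\]

\begin{lemma}\label{stable}
A sequence of normalized bodies with $\varepsilon\to0$ converges to the unit ball
in the Hausdorff distance.
\end{lemma}

\begin{proof}
Use coordinates along the axes of the John ellipsoid, in increasing order of
length. Then $|X_i\nu_i|\le Nu$ and $\int X_i\nu_i=|\Omega|$ for each $i$, so
\begin{equation}\label{axes}
\frac1{|\Sph^n|}\int gX_i\nu_i=\Big(\frac1N+O(\varepsilon)\Big)V_{N-k}.
\end{equation}
For $i=1$ the left side is at most $Cw_1V_{n-k}\le C(w_1/w_{k+1})V_{N-k}$.
So $w_{k+1}\le Cw_1$ when $\varepsilon$ is small.

Let $\phi(\lambda)$ be the value of $V_{N-k}$ on the image of $\Omega$ under the
map which multiplies the last coordinate by $\lambda$. Volume is convex along a
shadow system \cite{RS}. Applying this to the projections in Kubota's formula
shows that $\phi$ is convex. By \eqref{axes} with $i=N$,
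\[
\phi(0)\ge\phi(1)-\phi'(1)=\Big(\frac kN+O(\varepsilon)\Big)\phi(1).
\]
Since $\phi(0)\le Cw_k\cdots w_n$ and $\phi(1)\asymp w_{k+1}\cdots w_N$, we get
$w_N\le Cw_k$. All the $w_i$ are thus comparable, and the normalization gives
$w_i\asymp1$.

So every subsequence has a further subsequence converging to a body with interior
points, and $\int|g-1|\to0$. Curvature measures are weakly continuous. Hence in
the limit the curvature measure corresponding to $E_k$ equals the boundary area
measure. By a theorem of Schneider \cite{Schneider}, a convex body with interior
points for which these two measures are proportional is a ball. The normalization
fixes its centre and radius.
\end{proof}

\begin{theorem}\label{inequality}
There is $\theta=\theta(n)>0$ such that, for $\beta$ large in terms of $n$, every
normalized body with $w_N\le e^{\theta\beta}w_{k+1}$ satisfies
\[
\int g^\beta(g-1)\ge\frac12\int(g-1)_+^2 .
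\]
\end{theorem}

\begin{proof}
Suppose first that $\varepsilon\le\varepsilon_0$, where $\varepsilon_0(n)$ is
small. By Lemma~\ref{stable}, $u$ is uniformly close to $1$, and so is the number
$\bar u=V_N/V_n$. Put
\[
\mathcal D=\int(1-g)=|\Sph^n|(V_n-V_{n-k})\le C\varepsilon_0 .
\]
Solve $\Delta\psi=N$ in $\Omega$ with $\partial_\nu\psi=\bar u$ on
$\partial\Omega$. Reilly's formula \cite{Reilly} and convexity give
$\int_\Omega(N^2-|D^2\psi|^2)\ge\bar u^2\int H$. Hence
\[
\int_\Omega|D^2\psi-\mathrm{Id}|^2\le n\bar u|\Sph^n|
\Big(V_n-\frac{V_NV_{n-1}}{V_n}\Big)\le n\bar u\,\mathcal D,
\]
where we used $V_{n-1}/V_n\ge V_{n-k}/V_{N-k}$. The Poincar\'e and trace
inequalities hold uniformly on convex bodies with $\frac12\le u\le2$. So there is
$b\in\R^N$ with $\int|X-b-D\psi|^2\le C\mathcal D$. Taking normal components,
\[
\int v^2\le C_1\mathcal D,\qquad\text{where }v=\frac{u-b\cdot\nu}{\bar u}-1
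\text{ and }C_1=C_1(n).
\]
As $\varepsilon_0\to0$ this forces $\int(b\cdot\nu)^2\to0$, and so $b\to0$.
We fix $\varepsilon_0$ so that $|v|\le1/8$.

For $\beta\ge16C_1$ we have the pointwise inequality
\begin{equation}\label{young}
(g-1)v\le\frac{v^2}{2C_1}+\frac14(g^\beta-1)(g-1).
\end{equation}
This is clear if $|g-1|\le|v|/(2C_1)$, and otherwise
$|g^\beta-1|\ge\frac12\min\{\beta|g-1|,1\}\ge4|v|$. Since $\int g\nu=\int\nu=0$
and $\int(g-1)u=0$, the left side of \eqref{young} has integral $\mathcal D$. So
$\mathcal D\le\frac12\int(g^\beta-1)(g-1)$, and
\[
\int g^\beta(g-1)=\int(g^\beta-1)(g-1)-\mathcal D\ge\frac12\int(g-1)^2 .
\]

Now suppose that $\varepsilon\ge\varepsilon_0$. We use $u\le2w_N$, and Jensen's
inequality with weight $u$ for the function $y\mapsto y(1+y)^\beta$, to get
\[
\int g^\beta(g-1)_+\ge c\,\varepsilon_0(1+\varepsilon_0)^\beta\frac{V_N}{w_N}.
\]
On the other hand,
\[
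\int g^\beta(1-g)_+\le\int g=|\Sph^n|V_{n-k}\le C\frac{V_N}{w_{k+1}}.
\]
With $\theta=\frac12\log(1+\varepsilon_0)$ and $\beta$ large, the first integral
is at least twice the second. The result follows, as
$g^\beta(g-1)_+\ge(g-1)_+^2$.
\end{proof}

We say that a solution is \emph{asymptotically round} if suitable translates and
dilates of $\Omega_\tau$ converge to the unit ball in the Hausdorff distance.

\begin{corollary}\label{round}
For $\beta\ge\beta_0(n)$, the scale invariant ratio
\[
I=\big(V_{N-k}^{1/(N-k)}V_N^{-1/N}\big)^{N/k}\ge1
\]
is nonincreasing for $\tau\ge\tau_0$, and the solution is asymptotically round.
\end{corollary}

\begin{proof}
The variation formula gives
\begin{equation}\label{dI}
\frac{d}{d\tau}\log I=-\frac N{k|\Sph^n|}\Big(\frac\rho\lambda\Big)^{1+\alpha}
\bigg[\frac1{V_N}\int g^\beta(g-1)\bigg].
\end{equation}
Here $\lambda=(V_N/V_{N-k})^{1/k}$ is computed on $\Omega_\tau$, and the square
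bracket on its normalized copy. Also
\begin{equation}\label{Iw}
I\asymp\frac{(w_{k+1}\cdots w_N)^{1/(N-k)}}{(w_1\cdots w_k)^{1/k}},
\end{equation}
so by \eqref{product},
\begin{equation}\label{Ibounds}
c\Big(\frac{w_{k+1}}\rho\Big)^{1+1/\alpha}\le I\le
C\hat D^{1+1/\alpha}\Big(\frac{w_{k+1}}{w_N}\Big)^{1/N}.
\end{equation}

Take $\tau_1$ as in Theorem~\ref{nocylinder} and put $\tau_2=\tau_1-N\Gamma$.
Since $\hat D(\tau_2)\ge e^{-N\Gamma}\hat D(\tau_1)$, that theorem gives
$I(\tau_2)\ge c\alpha^{-2m}\hat D(\tau_1)^{1+1/\alpha}$. Consider any
$\tau\in[\tau_0,\tau_2]$ with $I(\tau)\ge I(\tau_2)/2$. By \eqref{record} and
\eqref{Ibounds}, at this time
\[
w_N/w_{k+1}\le C\alpha^{2mN}\le e^{\theta\beta},
\]
the last inequality being our final requirement on $\beta_0(n)$. So $I'(\tau)\le0$
by Theorem~\ref{inequality}. Following $I$ backwards from $\tau_2$, we see that
$I\ge I(\tau_2)$ and $I'\le0$ on all of $[\tau_0,\tau_2]$. As $\tau_2$ can be
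arbitrarily large, $I$ is nonincreasing on $[\tau_0,\infty)$.

By \eqref{Iw}, $w_N/w_1\le CI^N$ stays bounded. So the $w_i$ and $\lambda$ are
comparable to $\rho$, with constants depending on the solution. By \eqref{dI} and
Theorem~\ref{inequality}, $\int(g-1)_+^2\to0$ along a sequence of times tending to
infinity. Along this sequence $\varepsilon\to0$, and so $I\to1$ by
Lemma~\ref{stable}. By monotonicity $I\to1$ as $\tau\to\infty$. Finally,
$V_{N-k}^{1/(N-k)}\ge V_n^{1/n}\ge V_N^{1/N}$, so every limit of the normalized
bodies gives equality in the isoperimetric inequality, and is the unit ball.
\end{proof}

\subsection{The pinching estimate for surfaces}\label{pinching}
Now let $F$ be as in Theorem~\ref{surfaces}. Symmetry gives
$p(1/\lambda)=\alpha-p(\lambda)$, so $p$ is nondecreasing on $(0,\infty)$ and
$p(1)=\alpha/2$. Thus $\log F$ is convex and increasing in
$(\log\kappa_1,\log\kappa_2)$, and hence convex in $(r_1,r_2)$. So $f$ has convex
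superlevel sets, and being homogeneous of degree one it is concave. Also
$F\ge K^{\alpha/2}$, so $f\le\sqrt{r_1r_2}$ vanishes on the boundary of the
positive cone.

\begin{theorem}\label{pinch}
The maximum of $G=F\cdot(r_1-r_2)$ is nonincreasing in $t$, and the solution is
asymptotically round.
\end{theorem}

\begin{proof}
Put $d=r_1-r_2$. Where $d>0$ we can use $(F,G)$ as local coordinates on the space
of radii, and write $r_i=R_i(F,G)$. Then $\partial_GR_1>0>\partial_GR_2$. A prime
will denote $\partial/\partial F$. Put $\lambda=r_2/r_1$, $p_1=p(\lambda)$ and
$p_2=\alpha-p_1$. Then $\partial F/\partial r_i=-Fp_i/r_i$, $0<p_1\le1$ and
$p_2\ge\alpha/2\ge\alpha-1$. Set
\[
P_1=1-p_1(1-\lambda)\ge\lambda,\qquad P_2=\lambda+p_2(1-\lambda).
\]
Differentiating the identities $F(R_1,R_2)=F$ and $R_1-R_2=G/F$, we find
$FR_2'=-yd$ and $FR_1'=-(1+y)d$, where $y>0$ and
\[
\frac y{1+y}=\frac{\lambda P_1}{P_2},\qquad
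\frac{F\lambda'}\lambda=\frac{(\alpha-1)(1-\lambda)}{p_2+\lambda p_1}
\in[0,1-\lambda].
\]
Moreover
\[
\lambda\frac{d}{d\lambda}\log\frac{\lambda P_1}{P_2}
=\frac{\lambda p_1}{P_1}+\frac{p_2}{P_2}
-\frac{(\alpha-1)\lambda(1-\lambda)^2}{P_1P_2}\frac{dp}{d\lambda}.
\]
After multiplication by $1-\lambda$, the first two terms lie in $[0,1]$ and the
subtracted term lies in $[0,2]$. Hence $|Fy'|\le2y(1+y)$, and so
\begin{equation}\label{signs}
\begin{aligned}
\frac{2(R_2')^2}d+R_2''&=\frac d{F^2}\big(2y(1+y)-Fy'\big)\ge0,\\
\frac{2(R_1')^2}d-R_1''&=\frac d{F^2}\big(2y(1+y)+Fy'\big)\ge0 .
\end{aligned}
\end{equation}

At a positive spatial maximum of $G$ we have $\nabla r_i=R_i'\nabla F$. With
subscripts on $F$ denoting derivatives on $\Sph^2$, we also have
\[
\nabla_2\nabla_2r_1\le R_1'F_{22}+R_1''F_2^2,\qquad
\nabla_1\nabla_1r_2\ge R_2'F_{11}+R_2''F_1^2 .
\]
By \eqref{commute} and the second variation of a simple eigenvalue,
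\[
\nabla_2\nabla_2r_1-\nabla_1\nabla_1r_2
=d+\frac2d\big((\nabla_1r_2)^2+(\nabla_2r_1)^2\big).
\]
Together with \eqref{signs}, these give $R_1'F_{22}-R_2'F_{11}\ge d$. Since
$\partial_tr_i=-F_{ii}-F$,
\begin{align*}
(R_1'\partial_GR_2-R_2'\partial_GR_1)\,\partial_tG
&=R_1'\partial_tr_2-R_2'\partial_tr_1\\
&=d-(R_1'F_{22}-R_2'F_{11})\le0 .
\end{align*}
The coefficient of $\partial_tG$ is positive, so $\max G$ is nonincreasing.

It follows that $d\le C(r_1r_2)^{\alpha/2}$, with $C$ depending on the solution.
By H\"older's inequality,
$\int_{\Sph^2}d\le C|M_t|^{\alpha/2}\le C(\diam\Omega_t)^\alpha$. Rescale
$\Omega_t$ about $q$ to have diameter $2$. As $\alpha>1$, the trace-free Hessian
of the support function then tends to zero in $L^1$. Every limiting support
function is therefore a constant plus a linear function, and so is that of a ball.
\end{proof}

\subsection{Convergence}
In view of Corollary~\ref{round} and Theorem~\ref{pinch}, it remains to show that
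an asymptotically round solution converges smoothly. Constants may now depend on
the solution. Put $\tilde u=(u-q\cdot z)/\rho$, $\tilde\rr=\rr/\rho$ and
$\tilde F=\rho^\alpha F$, so that $\partial_\tau\tilde u=\tilde u-\tilde F$.

Given $\eta>0$, at all late times $M_t$ lies between concentric spheres of radii
$(1\pm\eta)\rho$. Evolving the outer sphere to time $T$ shows that $q$ is within
$\rho((1+\eta)^{1+\alpha}-1)^{1/(1+\alpha)}$ of their centre. Hence
$\tilde u\to1$ uniformly. By \eqref{harnack}, up to factors tending to $1$,
$F(z,t)$ lies between the backward and forward difference quotients of $-u$ with
time step $\eta(T-t)$. Letting $t\to T$ and then $\eta\to0$ shows that
$\tilde F\to1$ uniformly.

Concavity of $f$ gives $\sum\partial f/\partial r_i\ge1$. So by \eqref{evolr}, at
a spatial maximum of $\tilde r_1$,
\[
\partial_\tau\tilde r_1\le(\alpha-1)\tilde F
-\big(\alpha\tilde F^{1+1/\alpha}-1\big)\tilde r_1 .
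\]
Thus $\tilde r_1$ is bounded. Since $f(\tilde\rr)\to1$ and $f$ vanishes on the
boundary of the positive cone, $\tilde\rr$ stays in a compact subset of that cone.
The equation for $\tilde u$ is now uniformly parabolic and concave. The
Krylov--Evans and Schauder estimates bound all derivatives, and $\tilde u\to1$ in
$C^\infty$.

To pass to the embeddings, let $\bar u$ be the mean of $\tilde u$ over $\Sph^n$,
and put $\psi=(\Delta+n)(\tilde u-\bar u)$ and $J=-\int_{\Sph^n}\psi\tilde u$.
Then $J$ is comparable to the squared $H^1$ norm of the part of $\tilde u$
orthogonal to the constant and linear functions. Expansion in spherical harmonics
gives $\int\psi^2\ge(n+2)J$ and
$\int|\tilde\rr-\bar u\,\mathrm{Id}|^2\le C\int\psi^2$. Since
$\tilde F=\bar u^{-\alpha}-\frac\alpha n\psi+o(1)|\tilde\rr-\bar u\,\mathrm{Id}|$,
\[
\frac{dJ}{d\tau}=2J+2\int_{\Sph^n}\psi\tilde F
\le\Big(2-\frac{2\alpha(n+2)}n+o(1)\Big)J .
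\]
So $J$ decays exponentially, and by interpolation so do $\nabla\tilde F$ and all
its derivatives. In the parametrization of \eqref{flow}, the normal satisfies
$\partial_\tau\nu=(\tilde\rr^{-1}\nabla\tilde F)(\nu)$. Hence the Gauss maps
converge smoothly to a diffeomorphism onto $\Sph^n$, and
$\tilde X=\tilde u(\nu)\nu+\nabla\tilde u(\nu)$ has the same limit. This proves
Theorems~\ref{main} and~\ref{surfaces}. \qed

\section{REMARKS AND EXTENSIONS}

\begin{remark}
The ratio $I$ need not decrease from the start of the flow. Take $n=2$, $k=1$, and
a long cylinder with hemispherical caps. After normalization, $g$ is close to
$3/4$ on the side and to $3/2$ on the caps. For any fixed $\beta$ the integral
$\int g^\beta(g-1)$ is therefore negative once the cylinder is long enough, and
the same is true of suitable smooth strictly convex approximations. So the
hypothesis on $w_N/w_{k+1}$ in Theorem~\ref{inequality} cannot be omitted. For the
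Gauss curvature, where $k+1=N$, it holds automatically.
\end{remark}

\begin{remark}
Lemma~\ref{basic} uses only the concavity of $f$ and the inequalities
$a^ir_i\ge a^1r_1$, so it holds for many other speeds. The particular form of
$E_k$ matters most in Section~\ref{ratio}, where we need $E_k$ to be the first
variation of an intrinsic volume.
\end{remark}

\begin{remark}
The threshold $\beta_0(n)$ is independent of $M_0$, although the time after which
$I$ decreases is not. It depends on the constant $\varepsilon_0(n)$, which we
obtained by compactness. Even with an explicit $\varepsilon_0$, the requirement
$C\alpha^{2mN}\le e^{\theta\beta}$ would make it large. The exponents between
$1/k$ and $\beta_0(n)$ not covered by the results quoted in the introduction seem
to need a different argument.
\end{remark}

\end{document}
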